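\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[round]{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\boldsymbol{D}}
\newcommand{\W}{\boldsymbol{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\sgn}{sgn}
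\DeclareMathOperator{\Law}{Law}

\begin{document}

\title{Uniqueness of Least-Action Incompressible Flows on an Interval via Wasserstein Relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brenier's least action problem on an interval minimizes the expected kinetic energy of a random path whose marginals are all uniform and whose endpoints have a given joint law. The minimizer was known to be unique when the pressure is smooth, a hypothesis that can fail. We prove that it is unique for every endpoint law. We also prove a stability estimate with a universal constant, and show that the minimal action is strictly decreasing in the concordance order. The proof relaxes the marginal constraints to a Wasserstein ball, uses the dual problem to order particle velocities by starting point, and then counts crossings. As applications, we answer two questions of Rahman, Vir\'ag and Vizer: every permuton is joined to the identity by exactly one path of minimal energy, and the reverse permuton is the one farthest from the identity. We also obtain uniqueness for one-dimensional multiphase flows and for one-directional data in a cube.
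\end{abstract}

\newpage

\section{Introduction}

The motion of an ideal incompressible fluid is a geodesic in the group of volume-preserving maps, see \citet{Arnold1966}. Since shortest paths in this group need not exist, \citet{Brenier1989} introduced \textit{generalized flows}. These are probability measures on particle paths whose marginal at every time is the uniform measure. The \textit{least action problem} minimizes the expected kinetic energy over generalized flows with a given joint law of the endpoints. It is a marginal problem with a continuum of marginals. Its Lagrange multiplier, the pressure, has a uniquely determined gradient \citep{Brenier1993}. The optimal flow itself need not be unique in dimension two, see \citet{Brenier1989}, \citet{BFS2009}, and recently \citet{Gwozdz2026}. This paper settles the uniqueness question on an interval.

The one-dimensional problem arises in two fields. In fluid mechanics, it describes rearrangements of a three-dimensional fluid that act on one coordinate \citep{Brenier2013}. In probability, it describes limits of permutation-valued processes \citep{RVV2019}, and its action governs large deviations of the interchange process \citep{KV2022}. Uniqueness is known when the endpoints reverse the interval, see \citet{Brenier1989} and \citet{RVV2019}. For general data, the closest result is that of \citet{BFS2009}, who prove uniqueness in dimension one if the pressure is smooth. \citet{Baradat2019} points to this conditional result as a reason why the regularity of the pressure matters. However, the estimate of \citet{AF2008} gives only bounded variation in space, and \citet{Brenier2013} exhibits one-dimensional data whose pressure is not $C^1$. The smoothness hypothesis is therefore a real restriction. On the probabilistic side, \citet{RVV2019} ask when the minimal energy path from the identity to a given permuton is unique, and whether its energy can exceed that of the path to the reverse permuton.

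Our duality step follows the treatment of marginal problems by \citet{FPX2023}. They let the prescribed marginals vary in Wasserstein balls, compute the Legendre transform of the value in the radius, and recover the original problem at radius zero. In the least action problem, this scheme produces Lipschitz potentials that are nearly optimal for the dual. We work with these potentials throughout and never use the pressure.

The theoretical contributions are as follows. First, we prove strong duality for the relaxed problem at every radius. We deduce that, among particles at the same place and time, those that started further left have weakly larger velocity. Second, we show that all optimal flows have the same joint law of position and velocity, and we bound the deviation from this law in terms of the excess action. Third, we show that this law determines the optimal flow, which gives uniqueness with no assumption on the data. Fourth, we prove that the minimal action is strictly decreasing in the concordance order.

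Several tools come from earlier work. \citet{MM2016} use a Wasserstein penalty on incompressibility for numerical purposes. Testing approximate multipliers against shifted flows is a device of \citet{Brenier1999}. Replacing two paths by their maximum and minimum is standard in Aubry--Mather theory \citep{Bangert1988}. Crossing counts appear in the boundary rigidity theorem of \citet{Otal1990} and in the study of sorting networks by \citet{DV2020}. Our commutator estimate is a weighted version of that of \citet{DL1989}. The new observation is that two optimal flows cross at a total rate fixed by the endpoint law, and that this forces the energy distance between their velocity laws to vanish.

We give three applications. The first answers the two questions of \citet{RVV2019}. The second concerns mixtures of several phases, where the data are two overlapping marginals. The third gives uniqueness in a cube of any dimension for data acting on one coordinate.

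Section~\ref{sec:setup} formulates the problem, its relaxation, and the three examples. Section~\ref{sec:duality} treats duality, Section~\ref{sec:unique} uniqueness, and Section~\ref{sec:stability} stability and strict monotonicity. Section~\ref{sec:examples} returns to the examples, and Section~\ref{sec:conclusion} concludes. All proofs are in the appendices.

The following notation is used throughout. Let $I=[0,1]$, and let $m$ be Lebesgue measure on $I$. Let $\Gamma$ be the set of probability measures on $I^2$ with both marginals equal to $m$. The copula of $\gamma\in\Gamma$ is $C_\gamma(a,x)=\gamma([0,a]\times[0,x])$. For $U\sim m$, set $\id=\Law(U,U)$ and $\rev=\Law(U,1-U)$, so that $C_{\rev}\le C_\gamma\le C_{\id}$. A \textit{flow} is a Borel probability measure $\eta$ on $\Omega=C([0,1];I)$. We write $X$ for the canonical process and $\eta_t$ for the law of $X_t$. Convergence of measures is weak convergence, and $\W_p$ is the Wasserstein distance of order $p$. Finally, $\sgn(0)=0$, $0\cdot\infty=0$, and
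\[
\kappa_\eps(x)=\frac{1}{2\eps}e^{-|x|/\eps},\qquad x\in\R .
\]

\section{The Least Action Problem and Motivating Examples}\label{sec:setup}

\subsection{A Review of the Least Action Problem}

The action of a path $\omega\in\Omega$ is $\A(\omega)=\frac12\int_0^1\dot\omega_t^2\,dt$ if $\omega\in H^1$, and $+\infty$ otherwise. The action of a flow is $\A(\eta)=\E_\eta[\A(X)]$. For $\gamma\in\Gamma$, let $\mathcal P_\gamma$ be the set of flows under which $(X_0,X_1)\sim\gamma$. The least action problem is
\begin{equation}\label{eq:primal}
\I(\gamma):=\inf_{\eta\in\Sigma(\gamma)}\A(\eta),\qquad
\Sigma(\gamma):=\{\eta\in\mathcal P_\gamma:\ \eta_t=m\text{ for all }t\in[0,1]\}.
\end{equation}
A minimizer is called \textit{optimal for} $\gamma$.

\begin{example}[\citealp{Brenier1989}]\label{ex:sine}
Let $(P_1,P_2,P_3)$ be uniform on the unit sphere of $\R^3$, and set $X_t=\frac12(1+P_1\cos\pi t+P_2\sin\pi t)$. By Archimedes' theorem, the law of $X$ belongs to $\Sigma(\rev)$. Its action is $\pi^2/24$. Conversely, under any flow in $\Sigma(\rev)$, the curve $t\mapsto X_t-\frac12$ joins antipodal points on the sphere of radius $12^{-1/2}$ in $L^2$. Hence $\I(\rev)=\pi^2/24$.
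\end{example}

\subsection{Wasserstein Relaxation}

The proof of strict monotonicity will perturb the kinetic energy, so we allow for a perturbation from the start.

\begin{assumption}\label{as:phi}
The function $\phi$ belongs to $C_c^\infty(\R^3)$, and $v\mapsto\frac12v^2+\phi(t,x,v)$ is convex for all $(t,x)$.
\end{assumption}

Set $\A^\phi(\omega)=\A(\omega)+\int_0^1\phi(t,\omega_t,\dot\omega_t)\,dt$, with the value $+\infty$ outside $H^1$, and $\A^\phi(\eta)=\E_\eta[\A^\phi(X)]$. Following \citet{FPX2023}, we replace the marginal constraints by a ball of radius $\delta\ge0$:
\begin{equation}\label{eq:relaxed}
\I^\phi(\gamma,\delta):=\inf\{\A^\phi(\eta):\ \eta\in\mathcal P_\gamma,\ \D(\eta)\le\delta\},
\qquad \D(\eta):=\int_0^1\W_1(\eta_t,m)\,dt .
\end{equation}
The superscript is dropped when $\phi=0$. Since $t\mapsto\eta_t$ is continuous, the feasible set at $\delta=0$ is $\Sigma(\gamma)$, and $\I(\gamma,0)=\I(\gamma)$.

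\subsection{Motivating Examples}

\subsubsection{Minimal Energy Paths of Permutons}

Elements of $\Gamma$ are also called permutons, because they are the scaling limits of permutations. The energy of a path $\nu=(\nu_t)_{t\in[0,1]}$ in $\Gamma$ is
\[
\mathcal E(\nu)=\sup_{0=t_0<\dots<t_n=1}\ \sum_{k=1}^n\frac{\W_2(\nu_{t_{k-1}},\nu_{t_k})^2}{t_k-t_{k-1}} .
\]
\citet{RVV2019} show that the path of minimal energy from $\id$ to $\rev$ is unique. It comes from Example~\ref{ex:sine}, which is also the limit of random sorting networks \citep{AHRV2007,Dauvergne2022}. Their two questions concern the other endpoints.

\subsubsection{Multiphase Flows and Overlapping Marginals}

In the models of \citet{Brenier1997,Brenier1999} and \citet{AF2009}, each particle carries a label $Z$ in a Polish space $\mathcal Z$. The data are two laws $\rho_0,\rho_1$ on $I\times\mathcal Z$, each with first marginal $m$, and with the same second marginal. The problem is
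\begin{equation}\label{eq:multiphase}
\inf\big\{\E[\A(X)]:\ (X_0,Z)\sim\rho_0,\ (X_1,Z)\sim\rho_1,\ X_t\sim m\text{ for all }t\big\},
\end{equation}
where the unknown is the law of $(X,Z)$. The law of $(X_0,X_1)$ is not prescribed.

\subsubsection{One-directional Data in a Cube}\label{sec:cube}

The least action problem in $I^d$ is defined as in \eqref{eq:primal}, with Lebesgue measure on $I^d$. We call its endpoint law \textit{one-directional} if it is the law of $((X_0,Z),(X_1,Z))$, where $(X_0,X_1)\sim\gamma\in\Gamma$ and $Z$ is independent and uniform on $I^{d-1}$. This covers the maps $(h(x_1),x_2,x_3)$ discussed by \citet{Brenier2013}.

\section{Strong Duality and Monotone Velocity Fields}\label{sec:duality}

\subsection{Strong Duality}

For $\lambda\ge0$, let $\Q_\lambda$ be the set of continuous functions $q:[0,1]\times I\to\R$ such that each $q(t,\cdot)$ is $\lambda$-Lipschitz and has mean zero under $m$. Let $\Q=\bigcup_\lambda\Q_\lambda$. For $q\in\Q$, $t\in(0,1]$ and $a,x\in I$, define
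\begin{equation}\label{eq:value}
S^\phi_q(t,a,x):=\inf_\omega\int_0^t\Big[\tfrac12\dot\omega_r^2+\phi(r,\omega_r,\dot\omega_r)-q(r,\omega_r)\Big]dr,
\end{equation}
where $\omega$ ranges over $H^1([0,t];I)$ with $\omega_0=a$ and $\omega_t=x$.

\begin{theorem}\label{thm:duality}
Under Assumption~\ref{as:phi}, for all $\gamma\in\Gamma$ and $\delta\ge0$,
\[
\I^\phi(\gamma,\delta)=\sup_{\lambda\ge0}\ \sup_{q\in\Q_\lambda}\left\{\int_{I^2}S_q^\phi(1,a,x)\,d\gamma(a,x)-\lambda\delta\right\}.
\]
\end{theorem}

The dual integrand is submodular in $(a,x)$, which has the following consequence.

\begin{corollary}\label{cor:monotone}
Under Assumption~\ref{as:phi}, $C_\gamma\ge C_{\gamma'}$ implies $\I^\phi(\gamma,\delta)\le\I^\phi(\gamma',\delta)$ for all $\delta\ge0$. In particular, the infimum in \eqref{eq:relaxed} is always finite and attained.
\end{corollary}

\subsection{Monotone Velocity Fields}

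For $\vartheta>0$, we say that $q\in\Q$ is $\vartheta$\textit{-optimal for} $\gamma$ if $\int S_q(1,a,x)\,d\gamma\ge\I(\gamma)-\vartheta$. Such potentials exist by Theorem~\ref{thm:duality}. The \textit{excess action} of $\eta\in\Sigma(\gamma)$ is $\Delta(\eta):=\A(\eta)-\I(\gamma)$.

\begin{proposition}\label{prop:field}
For every $q\in\Q$, there is a Borel function $u_q:(0,1)\times I\times I\to[-\infty,\infty]$ with the following properties.
\begin{enumerate}
\item[(i)] The map $a\mapsto u_q(t,a,x)$ is non-increasing for all $(t,x)$.
\item[(ii)] If $q$ is $\vartheta$-optimal for $\gamma$ and $\eta\in\Sigma(\gamma)$ has finite action, then
\begin{equation}\label{eq:calibration}
\E_\eta\int_0^1|\dot X_t-u_q(t,X_0,X_t)|^2\,dt\le4\big(\Delta(\eta)+\vartheta\big).
\end{equation}
\end{enumerate}
\end{proposition}

Inequalities of type \eqref{eq:calibration} appear in \citet{Brenier1999}. Property (i) is specific to dimension one.

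\section{Uniqueness of the Optimal Flow}\label{sec:unique}

Our main result is the following.

\begin{theorem}\label{thm:unique}
For every $\gamma\in\Gamma$, problem \eqref{eq:primal} has exactly one minimizer.
\end{theorem}

We denote the minimizer by $\eta^\gamma$. The theorem follows from the two results below.

\subsection{The Velocity Law}

Let $\eta\in\Sigma(\gamma)$ have finite action. The image of $dt\otimes\eta$ under $(t,\omega)\mapsto(t,\omega_t,\omega_0,\dot\omega_t)$ disintegrates as $dt\,dx\,\mu^\eta_{t,x}(da,dv)$. Thus $\mu^\eta_{t,x}$ is the law of the starting point and the current velocity of a particle found at $x$ at time $t$. The \textit{velocity law} of $\eta$ is
\[
F^\eta(t,x,w):=\mu^\eta_{t,x}\big(I\times(-\infty,w]\big).
\]

\begin{theorem}\label{thm:velocity}
If $\eta^1,\eta^2\in\Sigma(\gamma)$ have finite action, then
\[
\int_0^1\!\int_I\int_\R\big|F^{\eta^1}-F^{\eta^2}\big|^2\,dw\,dx\,dt\le4\sqrt{\Delta(\eta^1)}+4\sqrt{\Delta(\eta^2)} .
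\]
In particular, all optimal flows for $\gamma$ have the same velocity law.
\end{theorem}

The idea is to draw two particles independently from $\eta^i$ and $\eta^j$. They cross at a rate given by their relative speed $|v-v'|$. If both flows are optimal, Proposition~\ref{prop:field} says that crossings occur only in the direction that reverses the initial order. The total rate $K_{ij}$ is then the probability that the final order is reversed, which depends only on $\gamma$. So $2K_{12}-K_{11}-K_{22}$ vanishes, and this quantity is twice the left-hand side above.

\subsection{From Velocities to Paths}

Without a regular pressure, there is no well-posed differential equation from which to recover the paths. The difficulty comes from atoms of the velocity law, where particles with different starting points may travel together. We state the result for two endpoint laws, as this is needed in Section~\ref{sec:stability}.

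\begin{definition}
Two laws $\gamma^1,\gamma^2\in\Gamma$ are compatible if, for every $\vartheta>0$, some $q\in\Q$ is $\vartheta$-optimal for both.
\end{definition}

\begin{theorem}\label{thm:rigidity}
Let $\gamma^1,\gamma^2$ be compatible, and let $\eta^i$ be optimal for $\gamma^i$, $i=1,2$. If $F^{\eta^1}=F^{\eta^2}$ almost everywhere, then $\eta^1=\eta^2$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:unique} fails on the circle, where a half turn can be made in either direction. It also fails in the disc, see \citet{BFS2009}.
\end{remark}

\section{Stability and Strict Monotonicity}\label{sec:stability}

Uniqueness implies that approximate solutions converge along the whole sequence. The next result applies in particular to minimizers of \eqref{eq:relaxed} with $\phi=0$ as the radius tends to zero.

\begin{theorem}\label{thm:stability}
Let $\gamma\in\Gamma$, and let $\eta^n$ be flows whose endpoint laws converge to $\gamma$. Suppose that $\D(\eta^n)\to0$ and $\limsup_n\A(\eta^n)\le\I(\gamma)$. Then there are processes $X^n\sim\eta^n$ and $X\sim\eta^\gamma$ on one probability space such that $\E\|X^n-X\|_{H^1}^2\to0$.
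\end{theorem}

The inequality in Corollary~\ref{cor:monotone} is strict for the least action problem.

\begin{theorem}\label{thm:strict}
If $C_\gamma\ge C_{\gamma'}$ and $\gamma\ne\gamma'$, then $\I(\gamma)<\I(\gamma')$. In particular, $\I(\gamma)\le\pi^2/24$ for all $\gamma\in\Gamma$, with equality only for $\gamma=\rev$.
\end{theorem}

\section{Motivating Examples Revisited}\label{sec:examples}

\subsection{Minimal Energy Paths of Permutons}

The following proposition answers both questions of \citet{RVV2019}. They work on $[-1,1]$, which multiplies all energies by four.

\begin{proposition}\label{prop:permuton}
For every $\gamma\in\Gamma$, there is exactly one path of minimal energy in $\Gamma$ from $\id$ to $\gamma$, namely
\[
\nu_t=\Law\big(X_{(1-t)/2},X_{(1+t)/2}\big),\qquad X\sim\eta^\gamma .
\]
Its energy is $\I(\gamma)$. This is at most $\pi^2/24$, with equality only for $\gamma=\rev$.
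\end{proposition}

\subsection{Multiphase Flows and Overlapping Marginals}

Let $G_0(\cdot|z)$ and $G_1(\cdot|z)$ be the conditional distribution functions of $\rho_0$ and $\rho_1$ given the label. Let $\rho^\star$ be the law of $(G_0^{-1}(U|Z),G_1^{-1}(U|Z),Z)$, where $U\sim m$ is independent of $Z$. Let $\gamma^\star\in\Gamma$ be its projection on $I^2$.

\begin{proposition}\label{prop:multiphase}
\leavevmode
\begin{enumerate}
\item[(i)] Problem \eqref{eq:multiphase} has value $\I(\gamma^\star)$. A law of $(X,Z)$ solves it if and only if $X\sim\eta^{\gamma^\star}$ and $(X_0,X_1,Z)\sim\rho^\star$, and such a law exists.
\item[(ii)] Suppose that $G_0(\cdot|Z)$ is almost surely continuous. Then the optimal law of $(X,Z)$ is unique, and $X$ is a function of $(X_0,Z)$.
\end{enumerate}
\end{proposition}

The hypothesis in (ii) always holds for finitely or countably many phases, since the conditional laws are then absolutely continuous. It cannot be dropped. If $X_1=1-X_0$ and the label consists of $X_0$ and an independent coin, then the coin may or may not be correlated with $P_2$ in Example~\ref{ex:sine}.

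\subsection{One-directional Data in a Cube}

\begin{proposition}\label{prop:cube}
For the endpoint law of Section~\ref{sec:cube}, the least action problem in $I^d$ has exactly one solution. It is the law of $t\mapsto(X_t,Z)$, where $X\sim\eta^\gamma$ and $Z$ are independent.
\end{proposition}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that the least action problem on an interval has a unique and stable solution for all data, and that its value is strictly monotone in the concordance order. Some questions remain. Theorem~\ref{thm:velocity} gives a rate for the velocity law, but we have no rate for the law of the paths. The argument does not give a formula for $\eta^\gamma$, even for independent endpoints. Proposition~\ref{prop:permuton} concerns paths starting at the identity, and we have not treated paths between two arbitrary permutons.

\newpage
\appendix

\section{Preliminaries}

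We use the following known results.

\begin{enumerate}
\item[(P1)] \textit{Compactness.} Under Assumption~\ref{as:phi}, $\A^\phi$ is bounded below and has compact sublevel sets in $\Omega$, by the theorems of Tonelli and Arzel\`a--Ascoli. By Prokhorov's theorem, the same holds for $\eta\mapsto\A^\phi(\eta)$ on the space of flows.

\item[(P2)] \textit{Minimax} \citep{Fan1953}. Let $\mathcal K$ be a compact convex set in a Hausdorff topological vector space, and let $\mathcal L$ be convex. If $f:\mathcal K\times\mathcal L\to\R$ is convex and lower semicontinuous in the first variable and concave in the second, then $\min_{\mathcal K}\sup_{\mathcal L}f=\sup_{\mathcal L}\min_{\mathcal K}f$.

\item[(P3)] \textit{Gluing} (\citealp{Vorobev1962}; see Appendix A of \citealp{FPX2023} for Polish spaces). Laws on $E_1\times E_3$ and $E_2\times E_3$ with the same marginal on $E_3$ are marginals of one law on $E_1\times E_2\times E_3$.

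\item[(P4)] \textit{Concordance order} \citep{Tchen1980}. Let $S:I^2\to\R$ be continuous and submodular, that is, $S(a,x)+S(a',x')\le S(a,x')+S(a',x)$ whenever $a\le a'$ and $x\le x'$. If $\gamma,\gamma'\in\Gamma$ and $C_\gamma\ge C_{\gamma'}$, then $\int S\,d\gamma\le\int S\,d\gamma'$.

\item[(P5)] \textit{Representation of curves} \citep{Lisini2007}. Every process $(U,V)$ with $H^1$ paths and marginals $\nu_t$ satisfies $\E\int_0^1(\dot U_t^2+\dot V_t^2)\,dt\ge\mathcal E(\nu)$. If $\mathcal E(\nu)<\infty$, some such process attains equality.

\item[(P6)] \textit{Energy distance} (see \citealp{SR2013}). Let $F_1,F_2$ be distribution functions on $\R$ with finite first moments, and let $k_{ij}=\iint|v-v'|\,dF_i(v)\,dF_j(v')$. Then $k_{ij}=\int[F_i(1-F_j)+F_j(1-F_i)]\,dw$, and so
\[
2k_{12}-k_{11}-k_{22}=2\int_\R(F_1-F_2)^2\,dw .
\]
\end{enumerate}

\section{Technical Lemmas}

Lemma~\ref{lem:value} is used to prove the results of Section~\ref{sec:duality}. Lemmas~\ref{lem:shift} and~\ref{lem:branch} rely on those results. Lemma~\ref{lem:conservation} is independent of the rest.

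\begin{lemma}\label{lem:value}
Let Assumption~\ref{as:phi} hold and let $q\in\Q$.
\begin{enumerate}
\item[(i)] The infimum in \eqref{eq:value} is attained, and $S_q^\phi$ is continuous on $(0,1]\times I^2$. If $(t_n,a_n,x_n)\to(t,a,x)$ in this set, then any sequence of corresponding minimizers, rescaled to the time interval $[0,1]$, has a subsequence converging uniformly to a rescaled minimizer for $(t,a,x)$.
\item[(ii)] The function $S^\phi_q(t,\cdot,\cdot)$ is submodular. If $a\le a'$ and $\omega,\omega'$ are minimizers for $(t,a,x)$ and $(t,a',x)$, then $\omega\vee\omega'$ is a minimizer for $(t,a',x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After rescaling time, the cost of $\omega\in H^1([0,1];I)$ is
\[
J_t(\omega)=t\int_0^1\Big[\tfrac12(\dot\omega_r/t)^2+\phi(tr,\omega_r,\dot\omega_r/t)-q(tr,\omega_r)\Big]dr .
\]
As in (P1), $J_t$ has compact sublevel sets, so minimizers exist. Moreover, $J_t$ is continuous for the $H^1$ norm, and it is continuous in $t$ uniformly on bounded subsets of $H^1$.

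Let $\omega$ be a minimizer for $(t,a,x)$. There are $s_n\in[0,1]$ with $s_n\to0$ and affine paths $\ell_n$ in $I$ such that $(1-s_n)\omega+s_n\ell_n$ joins $a_n$ to $x_n$. Hence $\limsup_nS^\phi_q(t_n,a_n,x_n)\le S^\phi_q(t,a,x)$. The minimizers for $(t_n,a_n,x_n)$ are therefore bounded in $H^1$. By lower semicontinuity, each uniform limit point is a minimizer for $(t,a,x)$, and the values converge.

(ii) Two $H^1$ paths have the same derivative almost everywhere on the set where they agree. Thus the total cost of $\omega\wedge\omega'$ and $\omega\vee\omega'$ equals that of $\omega$ and $\omega'$. Applied to minimizers from $a$ to $x'$ and from $a'$ to $x$, this gives submodularity. In the second claim, $\omega\wedge\omega'$ and $\omega\vee\omega'$ have the endpoints of $\omega$ and $\omega'$ respectively, so both are minimizers.
\end{proof}

Let $\Lambda(x)=\operatorname{dist}(x,2\mathbb Z)$. This map folds $\R$ onto $I$. It is even, $2$-periodic and $1$-Lipschitz, and it is the identity on $I$. We extend $u_q$ to $x\in\R$ by $u_q(t,a,x):=u_q(t,a,\Lambda(x))$. The extension is still non-increasing in $a$.

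\begin{lemma}\label{lem:shift}
Let $\eps\in(0,1]$ and $\tau\in(0,\frac12)$. If $\eta$ is optimal for $\gamma$ and $q$ is $\eps^2$-optimal for $\gamma$, then
\[
\E_\eta\int_\tau^{1-\tau}\!\!\int_\R\kappa_\eps(x-X_t)\,|\dot X_t-u_q(t,X_0,x)|^2\,dx\,dt\le\frac{70\,\eps^2}{\tau}.
\]
\end{lemma}

\begin{proof}
Let $H$ have density $\kappa_\eps$ and be independent of $X\sim\eta$. Set
\[
\chi(t)=\min\{t/\tau,\,1,\,(1-t)/\tau\},\qquad Y_t=\Lambda\big(X_t+H\chi(t)\big).
\]
Since $\Lambda$ is even and $H$ is symmetric, $Y_t$ has the law of $\Lambda(-X_t+H\chi(t))$. It therefore has the law of $\Lambda(V+H\chi(t))$, with $V$ independent of $H$ and uniform on the full period $[-1,1]$. This law is $m$. As $Y$ has the same endpoints as $X$, its law belongs to $\Sigma(\gamma)$.

We have $|\dot Y|\le|\dot X+H\dot\chi|$, $\E H=0$, $\E H^2=2\eps^2$ and $\int\dot\chi^2=2/\tau$. So the excess action of $Y$ is at most $2\eps^2/\tau$. Apply \eqref{eq:calibration} to $Y$, and keep only the part where $t\in(\tau,1-\tau)$ and $X_t+H\in(0,1)$. There $Y_t=X_t+H$ and $\dot Y_t=\dot X_t$, so
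\[
\E\int_\tau^{1-\tau}\!\!\int_I\kappa_\eps(z-X_t)\,|\dot X_t-u_q(t,X_0,z)|^2\,dz\,dt\le4\Big(\frac{2\eps^2}{\tau}+\eps^2\Big)\le\frac{10\,\eps^2}{\tau}.
\]

To pass from $I$ to $\R$, let $y\in I$, $k\in\mathbb Z$, $x\in[k,k+1]$ and $z=\Lambda(x)$. Then $|x-y|\ge|z-y|$, and also $|x-y|\ge|k|-1\ge|z-y|+|k|-2$. Hence $\kappa_\eps(x-y)\le e^{-(|k|-2)^+}\kappa_\eps(z-y)$. The claim follows because $\Lambda$ maps $[k,k+1]$ isometrically onto $I$ and $\sum_ke^{-(|k|-2)^+}\le7$.
\end{proof}

\begin{lemma}\label{lem:branch}
Let $\gamma^1,\gamma^2$ be compatible. Let $X,Y$ be processes on one probability space, with laws optimal for $\gamma^1$ and $\gamma^2$, such that $X_0=Y_0$. Then, almost surely, either $X=Y$ or $X_t\ne Y_t$ for all $t\in(0,1)$.
\end{lemma}

\begin{proof}
For $\eps\in(0,1]$, take $q$ that is $\eps^2$-optimal for both laws, and write $u(x)=u_q(t,X_0,x)$. If $|X_t-Y_t|\le\eps$, then $\kappa_\eps(x-X_t)\le e\,\kappa_\eps(x-Y_t)$ for all $x$, and so
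\[
|\dot X_t-\dot Y_t|^2\le2\int\kappa_\eps(x-X_t)|\dot X_t-u(x)|^2dx+2e\int\kappa_\eps(x-Y_t)|\dot Y_t-u(x)|^2dx .
\]
Set $\theta_\eps(t)=\min\{|X_t-Y_t|/\eps,1\}$. By Lemma~\ref{lem:shift},
\[
\E\int_\tau^{1-\tau}\dot\theta_\eps^2\,dt\le\frac{140(1+e)}{\tau}.
\]
By Fatou's lemma, almost surely a subsequence of $(\theta_{1/k})_k$ is bounded in $H^1(\tau,1-\tau)$. Its pointwise limit $\one\{X_t\ne Y_t\}$ is then continuous on $[\tau,1-\tau]$, and hence constant. Let $\tau\to0$ along a sequence.
\end{proof}

\begin{lemma}\label{lem:conservation}
Let $g,b$ be real Borel functions on $(0,1)\times\R$ with $|g(t,x)|\le\one_I(x)$ and $bg\in L^1$, such that $\partial_tg+\partial_x(bg)=0$ in distributions. Suppose there are Borel functions $u^\eps$, $\eps\in(0,1]$, with values in $[-\infty,\infty]$, such that
\[
R_\eps(t,x):=\frac1\eps\left(\int\kappa_\eps(x-y)\,|g(t,y)|\,|b(t,y)-u^\eps(t,x)|^2\,dy\right)^{1/2}
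\]
is bounded in $L^2((\tau,1-\tau)\times\R)$, uniformly in $\eps$, for each $\tau\in(0,\frac12)$. Then $t\mapsto\int|g(t,x)|\,dx$ is almost everywhere constant.
\end{lemma}

\begin{proof}
For a function $f$, let $f_\eps$ denote its convolution with $\kappa_\eps$ in $x$. Put $w_\eps=|g|_\eps\le1$. Fix $t$ with $(bg)(t,\cdot)\in L^1$. If $g(t,\cdot)=0$ almost everywhere, set $\beta_\eps=E_\eps=0$. Otherwise $w_\eps>0$, and we set
\[
\beta_\eps=\frac{(b|g|)_\eps}{w_\eps},\qquad E_\eps=\beta_\eps g_\eps-(bg)_\eps .
\]
Both functions are locally Lipschitz in $x$, and $E_\eps=N/w_\eps$ with
\[
N(x)=\iint\kappa_\eps(x-y)\kappa_\eps(x-z)\,|g(y)|\,g(z)\,\big(b(y)-b(z)\big)\,dy\,dz .
\]
Let $T(x)$ be the integral of the absolute value of this integrand. The bound $|b(y)-b(z)|\le|b(y)-u^\eps(x)|+|b(z)-u^\eps(x)|$ and the Cauchy--Schwarz inequality give $T\le2\eps w_\eps^{3/2}R_\eps$. Since $|\kappa_\eps'|=\kappa_\eps/\eps$ almost everywhere, we have $|\partial_xN|\le2T/\eps$ and $|\partial_xw_\eps|\le w_\eps/\eps$. Therefore
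\begin{equation}\label{eq:commutator}
|E_\eps|\le2\eps\sqrt{w_\eps}\,R_\eps,\qquad|\partial_xE_\eps|\le6\sqrt{w_\eps}\,R_\eps .
\end{equation}
In particular, $\partial_xE_\eps\to0$ weakly in $L^2((\tau,1-\tau)\times\R)$.

The derivative $\partial_tg_\eps=-\partial_x(bg)_\eps$ is integrable on $(0,1)\times\R$. The chain rule gives
\[
\partial_t|g_\eps|=\sgn(g_\eps)\,\partial_xE_\eps-\partial_x\big(\beta_\eps|g_\eps|\big).
\]
For almost every $t$, the first two terms are integrable in $x$. The last term then has integral zero, because $|\beta_\eps g_\eps|\le|bg|_\eps$ vanishes at infinity. Thus, for $\zeta\in C_c^\infty((\tau,1-\tau))$,
\[
-\iint\dot\zeta\,|g_\eps|=\iint\zeta\,\sgn(g)\,\partial_xE_\eps+\iint\zeta\,\big(\sgn g_\eps-\sgn g\big)\,\partial_xE_\eps .
\]
The first term on the right tends to zero by weak convergence. By \eqref{eq:commutator}, the square of the second term is at most a constant times
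\[
\iint w_\eps\,|\sgn g_\eps-\sgn g|^2\le4\big\|w_\eps-|g|\big\|_{L^1}+4\|g_\eps-g\|_{L^1}.
\]
Here we used that $|g|\le|g_\eps-g|$ wherever the two signs differ. The right-hand side tends to zero. Hence $\iint\dot\zeta\,|g|=0$ for all such $\zeta$.
\end{proof}

\section{Proofs of Main Results}

\subsection{Proofs in Section~\ref{sec:duality}}

\subsubsection{Proof of Theorem~\ref{thm:duality}}

\textbf{Step 1.} We take the Legendre transform in the radius. The functional $\D$ is convex and continuous, with values in $[0,1]$. By (P1), the function $\delta\mapsto\I^\phi(\gamma,\delta)$ is therefore convex, non-increasing, bounded below and lower semicontinuous on $[0,\infty)$. It is finite for $\delta\ge1$, as shown by the flow $\eta^{\mathrm{lin}}\in\mathcal P_\gamma$ with affine paths. Extend it by $+\infty$ to $\delta<0$. The Fenchel--Moreau theorem gives, for all $\delta\ge0$,
\[
\I^\phi(\gamma,\delta)=\sup_{\lambda\ge0}\{\I^\star(\lambda)-\lambda\delta\},
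\]
where
\[
\I^\star(\lambda):=\inf_{\delta\ge0}\{\I^\phi(\gamma,\delta)+\lambda\delta\}=\inf_{\eta\in\mathcal P_\gamma}\{\A^\phi(\eta)+\lambda\D(\eta)\}.
\]
Negative $\lambda$ do not contribute, because the infimum over $\delta$ is then $-\infty$.

\textbf{Step 2.} We claim that
\[
\lambda\D(\eta)=\sup_{q\in\Q_\lambda}\Big\{-\E_\eta\int_0^1q(t,X_t)\,dt\Big\}.
\]
The inequality $\ge$ holds because $q(t,\cdot)$ is $\lambda$-Lipschitz with mean zero. For the converse, take $q\in\Q_\lambda$ with $\partial_xq=\psi$, where $\psi$ is any continuous function with $|\psi|\le\lambda$. The term in braces equals $\iint\psi(t,x)\,(\eta_t([0,x])-x)\,dx\,dt$. Its supremum over $\psi$ is $\lambda\iint|\eta_t([0,x])-x|\,dx\,dt=\lambda\D(\eta)$.

\textbf{Step 3.} Since $|q|\le\lambda$ on $\Q_\lambda$, the infima over $\eta$ are unchanged if we impose $\A^\phi(\eta)\le\A^\phi(\eta^{\mathrm{lin}})+2\lambda$. This defines a compact convex subset of $\mathcal P_\gamma$. By (P2),
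\[
\I^\star(\lambda)=\sup_{q\in\Q_\lambda}\ \inf_{\eta\in\mathcal P_\gamma}\E_\eta\Big[\A^\phi(X)-\int_0^1q(t,X_t)\,dt\Big].
\]
The inner infimum is at least $\int S^\phi_q(1,a,x)\,d\gamma$. By Lemma~\ref{lem:value}(i), the set of triples $(a,x,\omega)$ with $\omega$ a minimizer for $(1,a,x)$ is compact. It thus admits a Borel selection $(a,x)\mapsto\omega$. The image of $\gamma$ under this selection attains the bound. \qed

\subsubsection{Proof of Corollary~\ref{cor:monotone}}

By Lemma~\ref{lem:value} and (P4), for every $q\in\Q$,
\begin{equation}\label{eq:tchen}
\int S^\phi_q(1,a,x)\,d\gamma\le\int S^\phi_q(1,a,x)\,d\gamma'.
\end{equation}
Theorem~\ref{thm:duality} gives the first claim. Taking $\gamma'=\rev$ and using Example~\ref{ex:sine} shows that the value is finite. Attainment follows from (P1). \qed

\subsubsection{Proof of Proposition~\ref{prop:field}}

For $t>1/k$, let $y_k(t,a,x)$ be the largest value of $\omega_{t-1/k}$ among minimizers $\omega$ of \eqref{eq:value} with $\phi=0$. By Lemma~\ref{lem:value}, this value exists, is upper semicontinuous in $(t,a,x)$, and is non-decreasing in $a$. Hence
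\[
u_q(t,a,x):=\limsup_{k\to\infty}k\big(x-y_k(t,a,x)\big)
\]
is Borel and satisfies (i).

For (ii), fix a path $X\in H^1([0,1];I)$ with $X_0=a$, and define
\[
d(t):=\int_0^t\Big[\tfrac12\dot X_r^2-q(r,X_r)\Big]dr-S_q(t,a,X_t)\ \ge0,\qquad t\in(0,1].
\]
Let $\omega$ be a minimizer for $(t,a,X_t)$. Let $\tilde\omega$ follow $\omega$ on $[0,t]$ and $X$ on $[t,t+s]$. The cost of $\tilde\omega$ exceeds $S_q(t+s,a,X_{t+s})$ by exactly $d(t+s)-d(t)$. In particular, $d$ is non-decreasing.

Let $t\in(0,1)$ be a point where both $d$ and $X$ are differentiable. Take $s=1/k$, and choose $\omega$ attaining $y_k(t,a,X_t)$. The mean velocities of $\tilde\omega$ on $[t-s,t]$ and $[t,t+s]$ are
\[
u_k=k\big(X_t-y_k(t,a,X_t)\big),\qquad v_k=k(X_{t+s}-X_t).
\]
Replace $\tilde\omega$ on $[t-s,t+s]$ by its chord, which stays in $I$. By Jensen's inequality, the kinetic part of the cost decreases by at least
\[
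\frac s2(u_k^2+v_k^2)-s\Big(\frac{u_k+v_k}{2}\Big)^2=\frac s4(u_k-v_k)^2 .
\]
If $q\in\Q_\lambda$, the potential part changes by at most $2s\lambda$ times the oscillation of $\tilde\omega$ on $[t-s,t+s]$. This is $o(s)$, because the minimizers for $(t,a,X_t)$ are equicontinuous. Therefore
\[
\tfrac14(u_k-v_k)^2\le k\big(d(t+1/k)-d(t)\big)+o(1).
\]
Letting $k\to\infty$ gives $|\dot X_t-u_q(t,a,X_t)|^2\le4\dot d(t)$. Since $d$ is non-negative and non-decreasing, $\int_0^1\dot d\,dt\le d(1)$. Finally, for $\eta\in\Sigma(\gamma)$, the potential has mean zero under each $\eta_t$, so
\[
\E_\eta[d(1)]=\A(\eta)-\int S_q(1,a,x)\,d\gamma\le\Delta(\eta)+\vartheta .
\]
This proves \eqref{eq:calibration}. \qed

\subsection{Proofs in Section~\ref{sec:unique}}

\subsubsection{Proof of Theorem~\ref{thm:velocity}}

Write $\mu^i=\mu^{\eta^i}$. For $i,j\in\{1,2\}$, define measures in the variables $(a,v,a',v')\in(I\times\R)^2$ by
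\begin{align*}
M^{ij}_\eps&=\int_0^1\!\iint_{I^2}\kappa_\eps(x-y)\,\mu^i_{t,x}\otimes\mu^j_{t,y}\,dx\,dy\,dt,\\
M^{ij}&=\int_0^1\!\int_I\mu^i_{t,x}\otimes\mu^j_{t,x}\,dx\,dt .
\end{align*}
Set $K_{ij}=\int|v-v'|\,dM^{ij}$, and let $\iota=(\gamma\otimes\gamma)\{(a-a')(x-x')<0\}$ be the probability of an inversion.

\textbf{Step 1.} We show that $M_\eps^{ij}\to M^{ij}$. The measures $M_\eps^{ij}$ have mass at most one, and the integral of $v^2+v'^2$ against them is at most $2\A(\eta^i)+2\A(\eta^j)$. So they are tight, and functions of linear growth are uniformly integrable. For bounded continuous $f,f'$, the integral of $f(a,v)f'(a',v')$ against $M_\eps^{ij}$ converges to its integral against $M^{ij}$, because $\kappa_\eps$ is an approximate identity in $L^2$. Such products determine the limit.

\textbf{Step 2.} We count signed crossings. Let $X\sim\eta^i$ and $Y\sim\eta^j$ be independent, and let $\Phi_\eps(z)=\int_{-\infty}^z\kappa_\eps$. Put $\psi=\sgn(a'-a)(v-v')$. Integrating the derivative of $t\mapsto\Phi_\eps(X_t-Y_t)$ gives
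\[
\int\psi\,dM^{ij}_\eps=\E\Big[\sgn(Y_0-X_0)\big(\Phi_\eps(X_1-Y_1)-\Phi_\eps(X_0-Y_0)\big)\Big].
\]
Almost surely $X_0\ne Y_0$ and $X_1\ne Y_1$. The variable in brackets thus converges boundedly to the indicator of $(X_0-Y_0)(X_1-Y_1)<0$. Hence $\int\psi\,dM^{ij}_\eps\to\iota$.

Let $B$ be the closed set $\{(a-a')(v-v')\ge0\}$. Then
\[
|v-v'|-2|v-v'|\one_B\le\psi\le|v-v'| .
\]
The lower bound is lower semicontinuous and the upper bound is continuous. Step 1 yields
\begin{equation}\label{eq:crossing}
K_{ij}-2\int_B|v-v'|\,dM^{ij}\le\iota\le K_{ij}.
\end{equation}

\textbf{Step 3.} We bound the integral over $B$. Let $q$ be $\vartheta$-optimal for $\gamma$. On $B$, if $v>v'$ then $a\ge a'$, and so $u_q(t,a,x)\le u_q(t,a',x)$. The case $v<v'$ is symmetric. In both cases,
\[
|v-v'|\le|v-u_q(t,a,x)|+|v'-u_q(t,a',x)| .
\]
Integrate against $\mu^1_{t,x}\otimes\mu^2_{t,x}\,dx\,dt$, use \eqref{eq:calibration} with the Cauchy--Schwarz inequality, and let $\vartheta\to0$. This gives
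\[
\int_B|v-v'|\,dM^{12}\le2\sqrt{\Delta(\eta^1)}+2\sqrt{\Delta(\eta^2)} .
\]
By \eqref{eq:crossing}, we have $K_{11},K_{22}\ge\iota$ and $K_{12}\le\iota+4\sqrt{\Delta(\eta^1)}+4\sqrt{\Delta(\eta^2)}$. Applying (P6) at almost every $(t,x)$, we obtain
\[
2\iiint\big|F^{\eta^1}-F^{\eta^2}\big|^2=2K_{12}-K_{11}-K_{22}\le8\sqrt{\Delta(\eta^1)}+8\sqrt{\Delta(\eta^2)},
\]
which is the claim. \qed

\subsubsection{Proof of Theorem~\ref{thm:rigidity}}

Write $\mu^i=\mu^{\eta^i}$ and fix $\alpha\in(0,1)$. The density and the flux of the particles that started in $[0,\alpha]$ are
\[
c^i(t,x)=\int\one\{a\le\alpha\}\,d\mu^i_{t,x},\qquad j^i(t,x)=\int v\,\one\{a\le\alpha\}\,d\mu^i_{t,x},
\]
both extended by zero to $x\notin I$. For $\zeta\in C_c^\infty((0,1)\times\R)$, we have $\int_0^1\frac{d}{dt}\zeta(t,X_t)\,dt=0$. Multiplying by $\one\{X_0\le\alpha\}$ and taking expectations gives $\partial_tc^i+\partial_xj^i=0$. Set $g=c^1-c^2$ and $j=j^1-j^2$. Then $|g|\le\one_I$, $j\in L^1$ and $\partial_tg+\partial_xj=0$. We will show that $g=0$.

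\textbf{Step 1.} We show that $g$ is carried by a single velocity. Choose $q_n$ that is $2^{-n}$-optimal for both endpoint laws. By \eqref{eq:calibration}, for almost every $(t,x)$, both $\mu^1_{t,x}$ and $\mu^2_{t,x}$ are concentrated on
\[
\mathcal G_{t,x}=\{(a,v)\in I\times\R:\ u_{q_n}(t,a,x)\to v\}.
\]
This set is the graph of a non-increasing function on a subset of $I$. By hypothesis, the two measures also have the same $v$-marginal for almost every $(t,x)$, and its first moment is finite.

Fix such a point with $g(t,x)\ne0$. Then $\mathcal G_{t,x}$ meets both $\{a\le\alpha\}$ and $\{a>\alpha\}$. So there is $b\in\R$ with $v\ge b$ on the first part and $v\le b$ on the second. Set
\[
B_-=\{a\le\alpha,\ v=b\},\qquad B_+=\{a>\alpha,\ v=b\}.
\]
On $\mathcal G_{t,x}$, we have
\[
\one\{a\le\alpha\}=\one\{v>b\}+\one_{B_-}=\one\{v\ge b\}-\one_{B_+}.
\]
The signed measure $\sigma=\mu^1_{t,x}-\mu^2_{t,x}$ integrates functions of $v$ alone to zero. Hence $g=\sigma(B_-)=-\sigma(B_+)$ and $j=b\,\sigma(B_-)$. It follows that
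\begin{equation}\label{eq:atom}
j=bg,\qquad(\mu^1_{t,x}+\mu^2_{t,x})(B_\pm)\ge|g| .
\end{equation}

At points where $g=0$, we also have $j=0$. Indeed, if $\mathcal G_{t,x}$ meets both sets, the same computation applies. If it does not, then $\one\{a\le\alpha\}$ is constant on $\mathcal G_{t,x}$, and $j=0$ because $\int v\,d\sigma=0$. We may therefore define a Borel function $b$ by $b=j/g$ on $\{g\ne0\}$ and $b=0$ elsewhere, and $j=bg$ almost everywhere.

\textbf{Step 2.} We verify the hypothesis of Lemma~\ref{lem:conservation}. Let $q$ be $\eps^2$-optimal for both endpoint laws, and put $u^\eps(t,x)=u_q(t,\alpha,x)$. For almost every $(t,y)\in(0,1)\times I$ and all $x\in\R$,
\begin{equation}\label{eq:sandwich}
|g(t,y)|\,|b(t,y)-u^\eps(t,x)|^2\le\sum_{i=1}^2\int|v-u_q(t,a,x)|^2\,\mu^i_{t,y}(da,dv).
\end{equation}
To see this, assume $g(t,y)\ne0$, and take the sets $B_\pm$ at $(t,y)$. If $u^\eps(t,x)\ge b(t,y)$, monotonicity in $a$ gives
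\[
u_q(t,a,x)-v\ge u^\eps(t,x)-b(t,y)\ge0\quad\text{on }B_- .
\]
If $u^\eps(t,x)<b(t,y)$, the reverse inequalities hold on $B_+$. In either case, \eqref{eq:sandwich} follows from \eqref{eq:atom}.

Multiply \eqref{eq:sandwich} by $\eps^{-2}\kappa_\eps(x-y)$ and integrate. Lemma~\ref{lem:shift} gives
\[
\int_\tau^{1-\tau}\!\!\int_\R R_\eps^2\,dx\,dt\le\frac{140}{\tau}.
\]
By Lemma~\ref{lem:conservation}, $\int|g(t,x)|\,dx$ is almost everywhere constant.

\textbf{Step 3.} We identify the constant. For almost every $t$,
\[
\int_I\big|c^i(t,x)-\one\{x\le\alpha\}\big|\,dx=\eta^i(X_t\le\alpha<X_0)+\eta^i(X_0\le\alpha<X_t).
\]
The right-hand side tends to zero as $t\to0$, because paths are continuous and $\eta^i(X_0=\alpha)=0$. So the constant is zero and $g=0$. Thus
\[
\eta^1(X_0\le\alpha,\,X_t\le x)=\eta^2(X_0\le\alpha,\,X_t\le x)
\]
for all $x$ and almost every $t$. Both sides are continuous in $t$, since each $X_t$ is atomless. As $\alpha$ was arbitrary, $(X_0,X_{1/2})$ has the same law under both flows.

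\textbf{Step 4.} By (P3), there are processes $X\sim\eta^1$ and $Y\sim\eta^2$ with $X_0=Y_0$ and $X_{1/2}=Y_{1/2}$. Lemma~\ref{lem:branch} gives $X=Y$ almost surely. \qed

\subsubsection{Proof of Theorem~\ref{thm:unique}}

A minimizer exists by Corollary~\ref{cor:monotone}. Two minimizers have the same velocity law by Theorem~\ref{thm:velocity}. Since $\gamma$ is compatible with itself by Theorem~\ref{thm:duality}, they coincide by Theorem~\ref{thm:rigidity}. \qed

\subsection{Proofs in Section~\ref{sec:stability}}

\subsubsection{Proof of Theorem~\ref{thm:stability}}

By (P1), the sequence is relatively compact. Each limit point lies in $\Sigma(\gamma)$ and has action at most $\I(\gamma)$. By Theorem~\ref{thm:unique}, $\eta^n\to\eta^\gamma$, and then $\A(\eta^n)\to\A(\eta^\gamma)$. Skorokhod's representation gives versions with $X^n\to X$ uniformly, almost surely. For large $n$, the derivatives $\dot X^n$ are bounded in $L^2(dt\otimes\mathbb P)$, so they converge weakly to $\dot X$. Their norms converge as well, and so the convergence is strong. \qed

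\subsubsection{Proof of Theorem~\ref{thm:strict}}

Let $C_\gamma\ge C_{\gamma'}$. By Corollary~\ref{cor:monotone}, it suffices to show that $\I(\gamma)=\I(\gamma')$ implies $\gamma=\gamma'$. Assume this equality. By \eqref{eq:tchen}, a potential that is $\vartheta$-optimal for $\gamma$ is also $\vartheta$-optimal for $\gamma'$. The two laws are therefore compatible.

Fix $\phi\in C_c^\infty(\R^3)$, and write $\langle\phi,\eta\rangle=\E_\eta\int_0^1\phi(t,X_t,\dot X_t)\,dt$. For small $s>0$, the function $s\phi$ satisfies Assumption~\ref{as:phi}. Let $\eta^s$ attain $\I^{s\phi}(\gamma,0)$. By Corollary~\ref{cor:monotone},
\[
\A(\eta^s)+s\langle\phi,\eta^s\rangle\le\I^{s\phi}(\gamma',0)\le\I(\gamma')+s\langle\phi,\eta^{\gamma'}\rangle .
\]
We also have $\A(\eta^s)\ge\I(\gamma)=\I(\gamma')$. Hence $\langle\phi,\eta^s\rangle\le\langle\phi,\eta^{\gamma'}\rangle$, and $\A(\eta^s)\to\I(\gamma)$ as $s\to0$. Theorem~\ref{thm:stability} now gives $\langle\phi,\eta^\gamma\rangle\le\langle\phi,\eta^{\gamma'}\rangle$. The same holds for $-\phi$, so the two flows have the same velocity law. By Theorem~\ref{thm:rigidity} they coincide, and $\gamma=\gamma'$.

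The last claim follows from $C_\gamma\ge C_{\rev}$ and Example~\ref{ex:sine}. \qed

\subsection{Proofs in Section~\ref{sec:examples}}

\subsubsection{Proof of Proposition~\ref{prop:permuton}}

Let $\nu$ be a path of finite energy in $\Gamma$ from $\id$ to $\gamma$, and let $(U,V)$ attain equality in (P5). Since $U_0=V_0$, we can define an $H^1$ process by $X_t=U_{1-2t}$ for $t\le\frac12$ and $X_t=V_{2t-1}$ for $t\ge\frac12$. Its law belongs to $\Sigma(\gamma)$, and
\[
\E[\A(X)]=\E\int_0^1(\dot U_t^2+\dot V_t^2)\,dt=\mathcal E(\nu).
\]
So $\mathcal E(\nu)\ge\I(\gamma)$. Equality forces $X\sim\eta^\gamma$, in which case $\nu$ is the stated path. Conversely, the stated path joins $\id$ to $\gamma$ in $\Gamma$, and its energy is at most $\I(\gamma)$ by the inequality in (P5). The bound on the energy is Theorem~\ref{thm:strict}. \qed

\subsubsection{Proof of Proposition~\ref{prop:multiphase}}

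(i) Let $(X,Z)$ be feasible, and let $\gamma=\Law(X_0,X_1)$. The Fr\'echet bound conditional on $Z$ gives
\[
C_\gamma(a,x)\le\E\big[G_0(a|Z)\wedge G_1(x|Z)\big]=C_{\gamma^\star}(a,x).
\]
Equality for all $(a,x)$ forces the conditional bound to be attained almost surely at all rational $(a,x)$. It is therefore equivalent to $(X_0,X_1,Z)\sim\rho^\star$. We have $\E[\A(X)]\ge\I(\gamma)\ge\I(\gamma^\star)$. By Theorems~\ref{thm:unique} and~\ref{thm:strict}, equality holds throughout if and only if $\gamma=\gamma^\star$ and $X\sim\eta^{\gamma^\star}$. Gluing $\eta^{\gamma^\star}$ and $\rho^\star$ along $(X_0,X_1)$ by (P3) produces such a law.

(ii) Let $(X,Z)$ be optimal, and let $X'$ be a conditionally independent copy of $X$ given $Z$. Almost surely $X_0\ne X_0'$, and $(X_0-X_0')(X_1-X_1')\ge0$ by (i). Set $Y=X\wedge X'$ if $X_0<X_0'$, and $Y=X\vee X'$ otherwise. Define $Y'$ in the same way with $X$ and $X'$ exchanged.

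The processes $Y$ and $Y'$ have the same law. Moreover, $\{Y_t,Y_t'\}=\{X_t,X_t'\}$ for all $t$, the two pairs have the same total action, and $(Y_0,Y_1)=(X_0,X_1)$. So the law of $Y$ is optimal for $\gamma^\star$. Since $Y_t=X_t$ for small $t$, Lemma~\ref{lem:branch} gives $Y=X$.

Hence $(X_0-X_0')(X_t-X_t')\ge0$ for all $t$, which means that $(X_0,X_t)$ is comonotone given $Z$. As $X_0$ is conditionally atomless, $X_t$ is the conditional quantile of $X_t$ at level $G_0(X_0|Z)$. Taking $t$ rational shows that $X$ is a function of $(X_0,Z)$.

The average of two optimal laws is optimal, so one function serves for both. They have the same marginal $\rho_0$ for $(X_0,Z)$, and therefore coincide. \qed

\subsubsection{Proof of Proposition~\ref{prop:cube}}

The stated flow is feasible and has action $\I(\gamma)$. The first coordinate $X$ of any feasible flow has its law in $\Sigma(\gamma)$, so it alone contributes at least $\I(\gamma)$. In an optimal flow, the remaining coordinates are therefore constant and equal to $Z$.

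For almost every $z$, conditionally on $Z=z$, the endpoints of $X$ have law $\gamma$ and $X_t\sim m$ for all rational $t$. By continuity, this conditional law belongs to $\Sigma(\gamma)$. The average of its action over $z$ is $\I(\gamma)$, so it is optimal for almost every $z$. By Theorem~\ref{thm:unique}, it equals $\eta^\gamma$. \qed

\end{document}
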